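# Unified quantum invariants of homology 3-spheres based on ideal triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** S. M. Mihalache, S. Suzuki and Y. Terashima defined an invariant of closed framed 3-manifolds by a state sum on an ideal triangulation, with a finite dimensional Hopf algebra as input. They asked whether it extends to the infinite dimensional quantum Borel subalgebra, for which each tetrahedron carries a quantum dilogarithm. We construct this extension for integral homology spheres, for every simple Lie algebra, and with $q$ an indeterminate. The state sum diverges, but it has an Abel sum in the Habiro ring. Up to a sign and a power of $q$, this sum is the unified Witten–Reshetikhin–Turaev invariant of Habiro and Lê. The summation theorem uses no R-matrices and no representations. It applies to a general class of graded Hopf algebras over $\mathbb Z[q^{\pm1}]$ which become finite over a central Hopf subalgebra at roots of unity.

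## 1. Introduction

The Witten–Reshetikhin–Turaev (WRT) invariants [W, RT] are defined for one root of unity at a time. K. Habiro [Ha2] found that, for $\mathfrak{sl}_2$ and an integral homology sphere $M$, they are the values of a single element of the ring
$$\widehat{\mathbb Z[q]}=\varprojlim_n \mathbb Z[q]/((q;q)_n),\qquad (q;q)_n=(1-q)\cdots(1-q^n).$$
Habiro and T. Lê [HL] constructed such an element $J_M^{\mathfrak g}$ for every simple Lie algebra $\mathfrak g$. Both constructions start from a surgery presentation and require a detailed study of integral forms of quantum groups.

Mihalache, Suzuki and Terashima [MST] took a different route to quantum invariants. They represent a closed framed 3-manifold by a weighted graph $\Gamma$ dual to an ideal triangulation, and attach a solution of the pentagon equation to each tetrahedron. For a finite dimensional Hopf algebra $H$, their invariant is the trace of an operator $A_\Gamma$ on a tensor power of $H$. For the quantum Borel subalgebra of $\mathfrak{sl}_2$, the tetrahedron operator is the quantum dilogarithm of [FK]. This algebra is infinite dimensional, so the trace diverges. Extending the invariant to it is posed as a problem in [MST, Section 1].

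This paper solves the problem for integral homology spheres and for all $\mathfrak g$. The quantum Borel subalgebra is graded, so we can form the power series $Z_t(\Gamma;H)=\mathrm{Tr}(t^{\deg}A_\Gamma)$. For $\mathfrak{sl}_2$ and a triangulation of $S^3$ with one tetrahedron, it is
$$\sum_{k,l\ge0}\binom{k+l}{k}_q\,q^{\,l-k-kl}\,t^{\,k+2l}.$$
At $q=1$ this equals $1/(1-t-t^2)$. The series diverges at $t=1$, but the rational function has the value $-1$ there. We show that the same thing happens modulo every $(q;q)_n$. The natural setting is the class of *cyclotomic* Hopf algebras (Definition 2.1). Such an algebra $H$ has a finite dimensional quotient $\bar H_\zeta$ at each root of unity $\zeta$, and a growth exponent $d$.

**Theorem 1.1.** *Let $H$ be a cyclotomic Hopf algebra. Let $\Gamma$ be a framed integral normal o-graph representing a framed integral homology sphere $(M,f)$.*

1. *For each $n$ there is $\delta(t)\in\mathbb Z[t]$ with $\delta(1)=\pm1$ such that $\delta(t)Z_t(\Gamma;H)$ is a polynomial in $t$ modulo $(q;q)_n$. Hence evaluation at $t=1$ defines an element $Z(\Gamma;H)\in\widehat{\mathbb Z[q]}$.*
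2. *The value of $Z(\Gamma;H)$ at any root of unity $\zeta$ is $\varepsilon^d Z(\Gamma;\bar H_\zeta)$. Here $Z(\Gamma;\bar H_\zeta)$ is the invariant of [MST], and $\varepsilon=\pm1$ depends only on $(M,f)$.*
3. *$Z(\Gamma;H)$ depends only on $(M,f)$.*

**Theorem 1.2.** *Let $\mathfrak g$ be a complex simple Lie algebra with $N$ positive roots. Its quantum Borel subalgebra $U_q(\mathfrak g^+)$ is cyclotomic with $d=N$. For every framed integral homology sphere $(M,f)$ there is an integer $k$ such that*
$$Z(M,f;U_q(\mathfrak g^+))=\varepsilon^N q^k J^{\mathfrak g}_M .$$

Thus one state sum on a triangulation gives the WRT invariants at all roots of unity. For $\mathfrak{sl}_2$ it is a $q$-hypergeometric sum with one $q$-binomial coefficient for each tetrahedron. The proof of Theorem 1.1 also explains why the Habiro ring appears. Near a root of unity, $A_\Gamma$ is a differential operator composed with a classical map of algebraic groups. The poles of its trace are controlled by a determinant, which at $t=1$ is $\pm|H_1(M)|=\pm1$.

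Several of our ideas have precedents. Resummation of R-matrix state sums of knots by determinants is due to L. Rozansky [Ro], and was developed by V. Huynh and Lê [HuL] and by D. Bar-Natan and R. van der Veen [BV]. Expansions of $q$-hypergeometric sums near all roots of unity are central to [GSWZ]. We obtain central Hopf subalgebras by the Poisson closure of C. De Concini, V. Kac and C. Procesi [DKP]. The comparison with surgery in Section 4 is an auxiliary step. It is the counterpart for o-graphs of a theorem of L. Chang and S. Cui [CC] on the Kuperberg invariant [Ku]. The identification in Theorem 1.2 uses [HL] and [CDGS], while the construction of the invariant does not.

We treat only integral homology spheres, and we do not express $k$ through classical invariants of the framing. The dilogarithm we use is the $q$-exponential, not its non-compact version.

Section 2 introduces cyclotomic Hopf algebras and shows that quantum Borel subalgebras are examples. Section 3 defines the invariant and proves Theorem 1.1. Section 4 compares the finite dimensional state sum with a surgery formula. Section 5 proves Theorem 1.2 and gives the explicit formulas for $\mathfrak{sl}_2$.

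## 2. Cyclotomic Hopf algebras

Put $\mathbb A=\mathbb Z[q^{\pm1}]$. For an $\mathbb A$-module $V$ and a root of unity $\zeta$, we write $V_\zeta=V\otimes_{\mathbb A}\mathbb C$, where $q\mapsto\zeta$. A superscript $+$ on a Hopf algebra denotes its augmentation ideal.

### 2.1. Definition

Let $H=\bigoplus_{n\ge0}H_n$ be a graded Hopf algebra over $\mathbb A$. Assume that $H_0=\mathbb A[X]$ is the group algebra of a lattice $X$, with basis $K_c$, $c\in X$. Let $\mathcal N$ be the algebra of right coinvariants of the projection $H\to H_0$. By Radford's biproduct theorem, $\mathcal N$ is a connected graded braided Hopf algebra, stable under conjugation by the $K_c$, and $H=\mathcal N\otimes H_0$.

**Definition 2.1.** We call $H$ ***cyclotomic*** if the following conditions hold.

- **C1.** Each $\mathcal N_n$ is a free $\mathbb A$-module of finite rank.
- **C2.** For every root of unity $\zeta$, the algebra $H_\zeta$ is a finitely generated module over a finitely generated central graded Hopf subalgebra $C$.

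For a choice of $C$, we put $\bar H_\zeta=H_\zeta/C^+H_\zeta$. This is a finite dimensional Hopf algebra.

**Lemma 2.2.** *Assume C1, and let $C\subset H_\zeta$ be any central graded Hopf subalgebra. Then $C=P\otimes\mathbb C[X']$, where $X'\subset X$ is a sublattice and $P=C\cap\mathcal N_\zeta$ is a polynomial ring in homogeneous variables. Moreover $\mathcal N_\zeta$ is a free graded $P$-module.*

*Proof.* The degree zero part of $C$ is a Hopf subalgebra of $\mathbb C[X]$, so it equals some $\mathbb C[X']$. The biproduct theorem for $C$ gives the decomposition.

Since $C$ is central, $X$ acts trivially on $P$ and $X'$ acts trivially on $\mathcal N_\zeta$. So the braiding between $P$ and $\mathcal N_\zeta$ is trivial. Hence $P$ is an ordinary commutative connected graded Hopf algebra, and $\mathcal N_\zeta$ is a connected $P$-module coalgebra containing it. Both assertions now follow from the structure theorems of Milnor and Moore [MM, Sections 4 and 7]. ∎

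Thus $C$ satisfies C2 exactly when $X'$ has finite index, $P$ has finitely many variables, and $\mathcal N_\zeta$ has finite rank over $P$. In that case the number $d$ of variables is the order of the pole of the Hilbert series of $\mathcal N$ at $t=1$. In particular $d$ does not depend on $\zeta$.

### 2.2. Quantum Borel subalgebra

Let $\mathfrak g$ have simple roots $\alpha_1,\dots,\alpha_r$ and root lattice $Q$. Write $(\alpha_i,\alpha_i)=2d_i$, with $d_i=1$ for short roots. To avoid square roots of $q$, we use the bilinear form
$$\langle\alpha_i,\alpha_j\rangle=\begin{cases}(\alpha_i,\alpha_j)&i<j,\\ d_i&i=j,\\ 0&i>j.\end{cases}$$
Its symmetrization $\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle$ is $(\alpha,\beta)$. The integer $\langle\alpha_i,\alpha_j\rangle$ is divisible by both $d_i$ and $d_j$.

Let $\mathbf f$ be Lusztig's divided power form of the positive part of the quantum group [Lu]. We rescale its product and coproduct by powers of $q^{1/2}$ so that its braiding is the transpose of $q^{\langle\,,\rangle}$. It is then defined over $\m�athbb A$, and is the generic Ringel–Hall algebra [Ri]. We use the following facts.

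- The algebra $\mathbf f$ is $Q$-graded with free components. Graded by height, it has Hilbert series $\prod_{\beta>0}(1-t^{\mathrm{ht}\,\beta})^{-1}$.
- It is generated by elements $\theta_i^{(n)}$ of degree $n\alpha_i$, which satisfy
$$\theta_i^{(k)}\theta_i^{(l)}=\binom{k+l}{k}_{q^{d_i}}\theta_i^{(k+l)},\qquad \Delta\theta_i^{(n)}=\sum_{k+l=n}\theta_i^{(k)}\otimes\theta_i^{(l)}.$$

Let $\mathcal N$ be the graded dual of $\mathbf f$, and let $E_i^n$ be dual to $\theta_i^{(n)}$. The ***quantum Borel subalgebra*** $U_q(\mathfrak g^+)$ is the biproduct of $\mathcal N$ and $\mathbb A[Q]$, graded by height. For $x\in\mathcal N$ of degree $\beta$ we have
$$K_\alpha x=q^{\langle\alpha,\beta\rangle}xK_\alpha,\qquad \Delta E_i=E_i\otimes1+K_{\alpha_i}\otimes E_i.$$
For $\mathfrak{sl}_2$ it has the basis $E^nK^c$, $n\ge0$, $c\in\mathbb Z$, with $KE=qEK$.

**Proposition 2.3.** *The Hopf algebra $H=U_q(\mathfrak g^+)$ is cyclotomic with $d=N$. If $\zeta$ has prime order $\ell>3$, then $\bar H_\zeta$ can be taken to be the biproduct of $\mathbb C[Q/\ell Q]$ and the Nichols algebra generated by the $E_i$.*

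*Proof.* Let $\zeta$ have any order $\ell$. Let $\ell_i$ be the order of $\zeta^{d_i}$, and put
$$\beta_i=\ell_i\alpha_i,\qquad e_i=E_i^{\ell_i},\qquad k_i=K_{\beta_i}.$$
Both $\langle\beta_i,Q\rangle$ and $\langle Q,\beta_i\rangle$ lie in $\ell\mathbb Z$. So in $H_\zeta$ the element $k_i$ is central, and $e_i$ commutes with all $K_\alpha$.

**The elements $e_i$ are central.** The intermediate binomial coefficients vanish at $\zeta$, so $e_i$ is primitive in $\mathcal N_\zeta$. Its braiding with every element is trivial. Hence the two maps
$$y\mapsto e_i(y_{(1)})y_{(2)},\qquad y\mapsto y_{(1)}e_i(y_{(2)})$$
are derivations of $\mathbf f_\zeta$. They agree on all $\theta_j^{(n)}$, so they are equal. This says that $e_i$ is central in $\mathcal N_\zeta$.

**A central Hopf subalgebra.** Put $q=\zeta e^h$. The center of $H_\zeta$ has the Poisson bracket $\{x,y\}=h^{-1}[\tilde x,\tilde y]\bmod h$, where $\tilde x,\tilde y$ are lifts. Let $C$ be the Poisson subalgebra generated by the $e_i$ and $k_i^{\pm1}$. The coproduct preserves brackets, the antipode reverses them, and $\Delta e_i=e_i\otimes1+k_i\otimes e_i$. So $C$ is a central graded Hopf subalgebra.

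Lemma 2.2 applies with $X'=\bigoplus_i\mathbb Z\beta_i$. The Hilbert series of $\mathcal N$ is the product of that of $P$ and that of a $P$-basis, and it has a pole of order $N$ at $t=1$. Therefore $P$ has at most $N$ variables, and the $P$-basis is finite if there are exactly $N$.

**Counting the variables.** The Lie bialgebra $C^+/(C^+)^2$ is $\mathfrak y\oplus\mathfrak n'$. Here $\mathfrak y$ has the basis $y_i=k_i-1$, and $\dim\mathfrak n'$ is the number of variables of $P$. The Lie algebra $\mathfrak n'$ is $Q$-graded and is generated by the classes $\bar e_i$. These are nonzero, since their degrees are minimal. We have
$$[y_i,\bar e_j]=\langle\beta_i,\beta_j\rangle\bar e_j,$$
the cobracket of $y_i$ is zero, and that of $\bar e_i$ is $y_i\wedge\bar e_i$.

In the Drinfeld double, let $\bar f_i$ be dual to $\bar e_i$. For reasons of degree, $[\bar e_i,\bar f_j]=\delta_{ij}\eta_i$ with $\eta_i$ of degree zero. By invariance of the scalar product, $\eta_i$ is dual to the weight of $\bar e_i$, up to a common sign. So, up to this sign, $\eta_i$ acts on $\bar e_j$ by
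$$\langle\beta_i,\beta_j\rangle+\langle\beta_j,\beta_i\rangle=(\beta_i,\beta_j),$$
and on $\bar f_j$ by the opposite scalar.

Either all $\ell_i$ equal $\ell$, or $\ell_i=\ell/d_i$ for all $i$. Hence $2(\beta_i,\beta_j)/(\beta_i,\beta_i)$ is the Cartan matrix of $\mathfrak g$ or its transpose. The Lie algebra generated by the $\bar e_i,\bar f_i$ therefore maps onto the simple Lie algebra with this matrix [Kac, Chapter 1]. That algebra has $N$ positive roots, so $\dim\mathfrak n'\ge N$. This proves C2 with $d=N$.

For a prime $\ell>3$, it also shows that the variables of $P$ have degrees $\ell\beta$, $\beta>0$. So $\mathcal N_\zeta/P^+\mathcal N_\zeta$ has dimension $\ell^N$. Its subalgebra generated by the $E_i$ maps onto the Nichols algebra. The latter is a twist of the positive part of the small quantum group, and also has dimension $\ell^N$. So the two coincide. ∎

## 3. Invariant of integral normal o-graphs

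### 3.1. The state sum

We recall the construction of [BP, MST] in terms of triangulations.

Consider an oriented ideal triangulation whose tetrahedra have ordered vertices $0,1,2,3$ and whose gluings preserve the order. Let $\Gamma$ be the dual graph. At a positive tetrahedron the faces $012$ and $023$ are incoming, and the faces $013$ and $123$ are outgoing. At a negative tetrahedron it is the other way round. We regard each vertex of $\Gamma$ as a crossing with the sign of its tetrahedron. The over strand joins $012$ and $013$, and the under strand joins $023$ and $123$.

An ***integral normal o-graph*** is such a graph with an integer weight $w(\mathsf f)$ on each edge, that is, on each triangle $\mathsf f$. It is ***closed*** if the triangulation has a single vertex, with spherical link, and $\Gamma$ has one component as a virtual link diagram. It then triangulates a closed manifold $M$. It is ***framed*** if it is closed and every edge $\mathsf e$ of the triangulation satisfies
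$$\sum_{\mathsf f}[\partial\mathsf f:\mathsf e]\,w(\mathsf f)=\frac{n(\mathsf e)}2-1. \tag{3.1}$$
Here $\partial[012]=[01]+[12]-[02]$, and $n(\mathsf e)$ counts the occurrences of $\mathsf e$ as an edge $02$ or $13$ of a tetrahedron. Equation (3.1) is the condition $\delta x=-c_P$ of [MST].

For a Hopf algebra $H$, define operators on $H\otimes H$ by
$$W(x\otimes y)=xy_{(1)}\otimes y_{(2)},\qquad W^{-1}(x\otimes y)=xS(y_{(1)})\otimes y_{(2)},$$
where $x$ lies on the over strand. Let $m$ be the number of edges of $\Gamma$. The operator $A_\Gamma$ on $H^{\otimes m}$ applies $W^{\pm1}$ at each vertex according to its sign, applies $S^{2w(\mathsf f)}$ on each edge, and permutes the factors as the edges prescribe.

We use the following result of [MST, Sections 3 and 4]. *Every closed framed 3-manifold with $b_1=0$ is represented by a framed integral normal o-graph. For a finite dimensional Hopf algebra or Hopf superalgebra $H$, the (super)trace $Z(\Gamma;H)=\mathrm{Tr}A_\Gamma$ is an invariant of the framed manifold.*

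Let $B$ be the integer $m\times m$ matrix obtained in the same way as $A_\Gamma$ from the maps $(x,y)\mapsto(x\pm y,y)$, ignoring the weights. We will see in Lemma 4.5 that
$$\det(1-B)=\pm|H_1(M)|,$$
where the right side is $0$ if $b_1(M)>0$.

In the rest of this section $M$ is an integral homology sphere, and we put $\varepsilon=\det(1-B)=\pm1$. This is the invariant for the exterior algebra on one generator, so it depends only on $(M,f)$.

### 3.2. Definition of invariant

Let $H$ be cyclotomic. Choose a homogeneous basis of $\mathcal N^{\otimes m}$, and multiply it on the right by the elements $K_{\mathbf c}$, $\mathbf c\in X^m$. This gives a basis of $H^{\otimes m}$.

For each $n$ there is a finite set $Y_n\subset X^m$, independent of $\mathbf c$, such that
$$A_\Gamma\big((\mathcal N^{\otimes m})_nK_{\mathbf c}\big)\subset\sum_{\mathbf s\in Y_n}(\mathcal N^{\otimes m})_nK_{B\mathbf c+\mathbf s}.$$
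A diagonal entry can be nonzero only if $(1-B)\mathbf c\in Y_n$. So there are finitely many nonzero diagonal entries in each degree $n$. We denote their sum by $\mathrm{Tr}_nA_\Gamma$. It does not depend on the basis of $\mathcal N^{\otimes m}$.

**Definition 3.1.** We put
$$Z_t(\Gamma;H)=\sum_{n\ge0}t^n\,\mathrm{Tr}_nA_\Gamma\in\mathbb A[[t]].$$

### 3.3. Expansion at a root of unity

Fix $\zeta$ and $C=\mathbb C[z_1,\dots,z_d][X']$ as in Lemma 2.2. Put $q=\zeta e^h$, and let $\tilde H$ be the $h$-adic completion of $H\otimes_{\mathbb A}\mathbb C[[h]]$.

Choose a homogeneous $P$-basis of $\mathcal N_\zeta$ and coset representatives of $X/X'$. Their products form a $C$-basis of $H_\zeta$, and we let $F$ be its span. Lift the $z_i$ and the $P$-basis to homogeneous elements of $\mathcal N\otimes_{\mathbb A}\mathbb C[[h]]$. This gives lifts $\tilde x$ of the basis vectors $x\in F$. We identify $(C\otimes F)[[h]]$ with $\tilde H$ by
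$$z^IK_c\otimes x\ \longmapsto\ \tilde z_1^{I_1}\cdots\tilde z_d^{I_d}\,\tilde x\,K_c\qquad(c\in X'). \tag{3.2}$$
The resulting basis of $\tilde H$ is of the kind used in Section 3.2, so we may use it to expand $Z_t$ in powers of $h$.

Let $\phi\colon C_1\to C_2$ be a homomorphism of finitely generated commutative algebras. For a linear map $T$ from a $C_1$-module to a $C_2$-module, put
$$[T,c]=T\circ c-\phi(c)\circ T .$$
We call $T$ ***differential along $\phi$*** if all sufficiently long iterated commutators vanish. A power series in $h$ is differential if each of its coefficients is. This property is preserved by compositions and tensor products. By the Leibniz rule, $T$ is differential as soon as $[T,c]$ is differential for every $c$ in a finite set of generators.

**Lemma 3.2.** *The product, the coproduct and the maps $S^{\pm1}$ of $\tilde H$ are differential along the corresponding maps of $C$.*

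*Proof.* **Left multiplications.** Put $\mathcal E=e^{\xi_1\tilde z_1}\cdots e^{\xi_d\tilde z_d}\in\tilde H[[\xi]]$. Call an element of $\tilde H[[\xi]]$ *polynomial* if it is a polynomial in $\xi$ modulo each power of $h$.

Since $z_i$ is central, $\mathrm{ad}\,\tilde z_i$ is divisible by $h$. Therefore $\mathcal E^{-1}y\,\mathcal E$ is polynomial for every $y\in\tilde H$. Likewise $\mathcal E^{-1}\partial_\xi^I\mathcal E$ is polynomial, and it is congruent to $\tilde z^I$ modulo $h$.

The elements (3.2) form a basis. So, order by order in $h$, we can write $\mathcal E^{-1}y\,\mathcal E\tilde x$ as a combination of the elements $\mathcal E^{-1}(\partial_\xi^I\mathcal E)\tilde x'K_c$ with coefficients polynomial in $\xi$. That is,
$$y\,\mathcal E\tilde x=\sum_{I,x',c} p_{I,x',c}(\xi)\,(\partial_\xi^I\mathcal E)\,\tilde x'K_c,$$
with finitely many terms modulo each power of $h$. Under (3.2), $\mathcal E\tilde x$ corresponds to $e^{\xi\cdot z}\otimes x$. Also, left multiplication by $y$ commutes with the action of $\mathbb C[X']$, which is by right multiplication. So left multiplication by $y$ is a matrix with entries $\sum z^IK_c\,p_{I,x',c}(\partial_z)$. In particular it is differential.

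**A criterion.** Suppose that for each generator $c$ of $C_1$ we have $TU_c=V_cT$, where $U_c\equiv c$ and $V_c\equiv\phi(c)$ modulo $h$ are differential along the identity. Then
$$[T,c]=h(V'T-TU')$$
with $U',V'$ differential. If $T$ is differential modulo $h^k$, then every $[T,c]$ is differential modulo $h^{k+1}$, and hence so is $T$. By induction, $T$ is differential.

Write $L_y$ and $R_y$ for left and right multiplication, and $\tilde c$ for a lift of $c$. We apply the criterion to the following identities, in this order:
$$R_yL_{\tilde c}=L_{\tilde c}R_y,\qquad \Delta L_{\tilde c}=L_{\Delta\tilde c}\Delta,\qquad S^{\pm1}L_{\tilde c}=R_{S^{\pm1}\tilde c}S^{\pm1}.$$
For the product $\mu$ we use $\mu(L_{\tilde c}\otimes1)=L_{\tilde c}\mu$ and $\mu(1\otimes R_{\tilde c})=R_{\tilde c}\mu$. ∎

Put $\delta_\zeta(t)=\prod_{i=1}^d\det(1-t^{\deg z_i}B)$.

**Proposition 3.3.** *Each coefficient of $Z_t(\Gamma;H)$ as a power series in $h$ is a polynomial in $t$ divided by a power of $\delta_\zeta(t)$. The constant coefficient is*
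$$\delta_\zeta(t)^{-1}\,\mathrm{Tr}\big(t^{\deg}A_\Gamma\mid\bar H_\zeta^{\otimes m}\big).$$

*Proof.* Let $\Phi$ be the operator $A_\Gamma$ for the Hopf algebra $C$. Since $C$ is commutative, $\Phi$ is an algebra automorphism of $C^{\otimes m}=\mathbb C[z][K^{\pm1}]$. Here $z$ now stands for $md$ variables. We have
$$\Phi(K_{\mathbf c})=K_{B\mathbf c},\qquad \Phi(z)=B(K)z+R(z),$$
where $B(K)$ is a matrix of Laurent polynomials and $R$ lies in the square of the ideal $(z)$. On $(C^+/(C^+)^2)^m$ the map $\Phi$ acts by $B$. So $B(1)$ is a direct sum of $d$ copies of $B$, one for each $z_i$.

By Lemma 3.2, each coefficient of $A_\Gamma$ is differential along $\Phi$. It is therefore a matrix, indexed by the basis of $F^{\otimes m}$, whose entries are finite sums of operators
$$T=\psi\cdot\Phi\circ\partial_z^J\,p(\mathsf D).$$
Here $\psi\in C^{\otimes m}$, $p$ is a polynomial, and $\mathsf D=K\partial_K$ is the vector of Euler operators. It suffices to compute the weighted sum of the diagonal entries of one such $T$ in the basis $z^IK_{\mathbf c}$.

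**The sum over $\mathbf c$.** Let $a_I(K)$ be the coefficient of $z^I$ in $\psi\,\Phi(\partial^Jz^I)$. The diagonal entry at $z^IK_{\mathbf c}$ is $p(\mathbf c)$ times the coefficient of $K_{(1-B)\mathbf c}$ in $a_I$. Since $1-B$ is an automorphism of the lattice $(X')^m$, the sum over $\mathbf c$ is
$$p\big((1-B)^{-1}\mathsf D\big)\,a_I\,\Big|_{K=1}. \tag{3.3}$$

**The sum over $I$.** For a polynomial $\varphi(z)$, Taylor's formula gives
$$\Phi(\varphi)=\sum_{J'}\frac{R^{J'}}{J'!}\,(\partial^{J'}\varphi)\big(B(K)z\big).$$
Substitute $\varphi=\partial^Jz^I$. The term indexed by $J'$ then has polynomial degree at least $|I|+|J'|-|J|$. So only the finitely many terms with $|J'|\le|J|$ contribute to $a_I$. We are reduced to operators
$$\varphi\mapsto z^{I'}(\partial^{J''}\varphi)(\mathsf Xz),\qquad |I'|=|J''|,\qquad \mathsf X=B(K),$$
with coefficients in $\mathbb C[K^{\pm1}]$ that do not depend on $I$.

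These operators are derivatives of $\varphi\mapsto\varphi(\mathsf Xz)$ with respect to the entries of $\mathsf X$. Let $\tau$ be the diagonal matrix with entries $t^{\deg z_i}$. MacMahon's identity says that
$$\sum_I t^{\deg z^I}\,[z^I]\,(\mathsf Xz)^I=\det(1-\tau\mathsf X)^{-1}.$$
Differentiating it, we see that $\sum_It^{\deg z^I}a_I$ is an element of $\mathbb C[t,K^{\pm1}]$ divided by a power of $\det(1-\tau B(K))$. At $K=1$ this determinant is $\delta_\zeta(t)$. Applying (3.3) proves the first assertion.

At $h=0$ we have $A_\Gamma(cx)=\Phi(c)A_\Gamma(x)$, so only terms with $J=0$ and $p=1$ occur. The calculation then sets $z=0$ and $K=1$ in $\psi$. This gives the matrix of $A_\Gamma$ on $\bar H_\zeta^{\otimes m}$, and proves the second assertion. ∎

### 3.4. Proof of Theorem 1.1

(1) The ring $\mathbb A/((q;q)_n)$ is free over $\mathbb Z$. So it embeds in the product of the rings $\mathbb C[h]/(h^{\nu})$, where $\zeta$ runs over the roots of $(q;q)_n$ and $\nu$ is the multiplicity of $\zeta$. By Proposition 3.3, there is a product $\delta(t)$ of powers of the $\delta_\zeta(t)$ such that $\delta(t)Z_t$ is a polynomial in each factor. Hence it is a polynomial modulo $(q;q)_n$.

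We have $\delta\in\mathbb Z[t]$, and $\delta(1)$ is a power of $\det(1-B)=\pm1$. The element
$$\delta(1)^{-1}\,(\delta Z_t)\big|_{t=1}\in\mathbb A/((q;q)_n)=\mathbb Z[q]/((q;q)_n)$$
does not depend on $\delta$, as one sees by comparing two choices with their product. So these elements are compatible as $n$ varies.

(2) Put $t=1$ in the second assertion of Proposition 3.3, and use $\delta_\zeta(1)=\varepsilon^d$.

(3) By (2) and [MST], the value at each root of unity depends only on $(M,f)$. An element of $\widehat{\mathbb Z[q]}$ is determined by its values at any infinite set of roots of unity of prime order [Ha1, Section 6]. ∎

## 4. Framed integral normal o-graph and surgery presentation

In this section $H$ is a finite dimensional Hopf algebra over $\mathbb C$, with distinguished group-like elements $a\in H$ and $b\in H^*$. We assume that $a$, $b$ and $S^2$ have odd order. Then $a^s$ and $b^t$ make sense for $s,t\in\mathbb Z[\frac12]$, and so do the powers of $\kappa=b(a)$.

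We write $x\doteq y$ if $x=\kappa^ky$, where $k\in\mathbb Z[\frac12]$ depends only on the diagrams and exponents involved, and not on $H$.

**Proposition 4.1.** *Let $\Gamma$ be a framed integral normal o-graph representing a closed manifold $M$. Then $Z(\Gamma;H)\doteq Z_{\mathrm{Hen}}(M;D)$, where the right side is the Hennings invariant of the Drinfeld double $D$ of $H$.*

### 4.1. Integrals and the Drinfeld double

We recall some standard facts; see [Ra, He, KR]. Let $\lambda^R$ be a right integral on $H$, and let $\Lambda^L\in H$ be a left cointegral with $\lambda^R(\Lambda^L)=1$. Then $\lambda^L=\lambda^R\circ S$ is a left integral, and $\Lambda^R=S(\Lambda^L)$ is a right cointegral. On the opposite side, integrals transform by $a^{\pm1}$ and cointegrals by $b^{\pm1}$.

The double $D$ contains $H$ and $H^{*\mathrm{cop}}$, and has the R-matrix $\sum e_i\otimes e^i$ given by dual bases. The elements $a^sb^t$ form a commutative group $G$ of group-like elements, which normalizes $H$ and $H^*$. We always keep track of the exponents $(s,t)$ themselves.

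The map $S^2$ and conjugation by $G$ multiply integrals and cointegrals by powers of $\kappa$. Each of $\lambda^L,\lambda^R$ takes a value $\doteq1$ on each of $\Lambda^L,\Lambda^R$. For either cointegral $\Lambda$, put $\Lambda_t=b^t(\Lambda_{(1)})\Lambda_{(2)}$. The facts above give:

**(I)** $H$ acts on $\Lambda_t$ from either side through a power of $b$. Moreover $S^2\Lambda_t\doteq\Lambda_t$, and both integrals take a value $\doteq1$ on $\Lambda_t$.

For $\Lambda=\Lambda^R$ we have $\Lambda_{(1)}S^{-1}(x)\otimes\Lambda_{(2)}=\Lambda_{(1)}\otimes\Lambda_{(2)}x$. Apply the right integral $\lambda^L\circ S$ to the first factor, and use $S^{2w}\Lambda\doteq\Lambda$. This gives
$$S^{2w}(x)\doteq\lambda^L\big(x\,S^{1-2w}(\Lambda^R_{(1)})\big)\,\Lambda^R_{(2)}. \tag{4.1}$$

The Drinfeld element is $u=\sum S(e^i)e_i$. It satisfies $u^{-1}=\sum e^iS^2(e_i)$ and $uS(u)^{-1}=a^{\pm1}b^{\pm1}$. Let $g\in G$ be the square root of $uS(u)^{-1}$. The map $S^2$ and conjugation by $g$ have odd order and the same square, so they agree. Thus $v=ug^{-1}$ is a ribbon element.

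The functional $\lambda_D(\varphi x)=\varphi(\Lambda^L)\lambda^R(x)$, for $\varphi\in H^*$ and $x\in H$, is a right integral of $D$. The functional $\mu_D=\lambda_D(g\,\cdot)$ is a trace. For a surgery link of $M$, apply $\mu_D$ to each component of the universal invariant, and normalize by the values of the $\pm1$-framed unknots. The result is $Z_{\mathrm{Hen}}(M;D)$.

### 4.2. Heegaard diagrams

Let $\Sigma$ be a compact oriented surface. A ***rotation structure*** $\gamma$ is a flat $G$-bundle on the unit tangent bundle of $\Sigma$ whose holonomy around a counterclockwise fiber is $g$. We write $\gamma(c)$ for the holonomy along the tangent lift of a closed curve $c$.

We evaluate a blackboard framed link diagram on $\Sigma$ as follows.

- Make the two strands at each crossing tangent with the same direction, and trivialize the bundle there.
- At a positive crossing, put $e_i$ on the over strand and $e^i$ on the under strand. At a negative crossing, put $S(e_i)$ and $e^i$.
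- Put the parallel transport on each arc, and multiply the labels along the orientation of each component, starting from a base point.

The R-matrix commutes with $G$ acting diagonally, so the trivializations matter only at the base points. On a disc this is the usual universal invariant. In particular it is invariant under framed Reidemeister moves, and a curl contributes $v^{\pm1}$. Doubling a component applies $\Delta$, with the first factor on the right-hand copy.

Now suppose that $\Sigma$ has one boundary component. Consider a Heegaard diagram $(\Sigma,\alpha,\beta)$ of a closed manifold minus a ball, with the $\beta$-curves above the $\alpha$-curves. We call $(\Sigma,\alpha,\beta,\gamma)$ ***admissible*** if the following hold.

- Each curve is oriented, and touches $\partial\Sigma$ at its base point with the boundary on its left.
- The base points of $\alpha$-curves and of $\beta$-curves alternate along $\partial\Sigma$.
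- Each $g^{-1}\gamma(\beta_j)$ is a power of $a$, and each $g^{-1}\gamma(\alpha_j)$ is a power of $b$.

Let $L$ be a framed link lying between $\alpha$ and $\beta$. A $\beta$-curve passes only over other strands, so its product $y$ lies in $gH$. We apply $\lambda^L$ to $g^{-1}y$. Similarly the product $y$ on an $\alpha$-curve lies in $gH^*$. We evaluate $g^{-1}y$ on $\Lambda^R$, which is a left integral of $H^{*\mathrm{cop}}$. We apply $\mu_D$ to the components of $L$. The result is a scalar $\langle\beta|L|\alpha\rangle_\gamma$, well defined up to $\doteq$.

**Lemma 4.2.** *Sliding a component of $L$ over an $\alpha$-curve or a $\beta$-curve preserves $\langle\beta|L|\alpha\rangle_\gamma$. Sliding any strand over a closed component evaluated by $\mu_D$ preserves the evaluation of any diagram.*

*Proof.* The second assertion is the usual handle slide property of $\mu_D$ [He, KR].

For the first, let the curve be $\beta_j$, with product $y$. Take the parallel copy on its right, and perform the band sum at the base point. We may assume that the sum follows the orientation of $\beta_j$, since the other slide is the inverse move. The band adds two clockwise half turns, so the sliding strand receives $g^{-1/2}y_{(1)}g^{-1/2}$. This factor cancels, because
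$$y_{(1)}\lambda^L(g^{-1}y_{(2)})=\lambda^L(g^{-1}y)\,g .$$
The proof for $\alpha_j$ is the same, using $H^{*\mathrm{cop}}$. ∎

**Lemma 4.3.** *Let $c$ be a simple closed curve on $\Sigma$ lying above all other strands, with framing $\pm1$ relative to $\Sigma$, and evaluated by $\mu_D$. Up to $\doteq$, deleting $c$ has the same effect as multiplying the holonomy of every loop $z$ by $b^{s(c\cdot z)}$. Here $c\cdot z$ is the intersection number, and $s$ depends only on $\gamma(c)$ and the framing.*

*Proof.* The product on $c$ is $v^{\pm1}b^tx$. Here $x\in H$ is a product of a power of $a$ and of $G$-conjugates of the crossing labels. The Drinfeld element commutes with $G$. Writing $g^2=a^{\epsilon}b^{\epsilon'}$ and $\Lambda=\Lambda^L$, we obtain
$$\mu_D(vb^tx)=\lambda^R\big(S^{-1}(\Lambda_t)\,x\big),\qquad \mu_D(v^{-1}b^tx)=\lambda^R\big(S^2(\Lambda_{t+\epsilon'})\,a^{\epsilon}x\big).$$
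By (I), each of these is $\doteq b^s(x)$ for an $s$ depending only on $t$ and the sign. The character $b^s$ is invariant under conjugation by $G$. So a strand passing under $c$ receives $\sum b^s(e_i)e^i=b^s$ at a positive crossing, and $b^{-s}$ at a negative one. ∎

**Lemma 4.4.** *For an admissible diagram of $M$, we have $\langle\beta|\emptyset|\alpha\rangle_\gamma\doteq Z_{\mathrm{Hen}}(M;D)$.*

*Proof.* The base points alternate. So there is a standard diagram $(\alpha^0,\beta^0)$ of $S^3$ with the same base points, which is a boundary connected sum of one-holed tori, each containing one crossing. Cutting $\Sigma$ along any system of based curves gives a planar surface. Hence we may assume that $\alpha=\alpha^0$, and that $\beta$ is taken to $\beta^0$ by a diffeomorphism fixing $\partial\Sigma$. Write this diffeomorphism as a product of Dehn twists.

Let $\beta'$ be the image of $\beta$ under one twist, along a curve $c$. Place $c$ between $\beta'$ and $L$, with the framing $\pm1$ whose surgery realizes this twist. Sliding $\beta'$ over $c$ turns it into $\beta$, lying below $c$. Now $c$ is on top, and Lemma 4.3 removes it.

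The change of holonomy in Lemma 4.3 does not affect $\gamma(c)$. So we can choose $\gamma'$ to be changed exactly into $\gamma$, and we get
$$\langle\beta'|\,c\cup L\,|\alpha\rangle_{\gamma'}\doteq\langle\beta|L|\alpha\rangle_\gamma .$$
This identity holds before any functional is applied to the $\alpha$- and $\beta$-curves.

We check that the new diagram is admissible. The condition on $\alpha$ holds because $\gamma'$ differs from $\gamma$ by powers of $b$. For $\beta'_j$, apply the identity to the diagram consisting of $\beta_j$ alone. It shows that $\gamma(\beta_j)\in H\gamma'(\beta_j')$. So the factor $b^t$ of $\gamma(\beta_j)\gamma'(\beta'_j)^{-1}$ lies in $H\cap H^*$, and it equals $1$. The exponent $t$ does not depend on $H$, while $b$ has arbitrarily large order for small quantum Borel subalgebras of $\mathfrak{sl}_2$. Hence $t=0$.

Repeating this step, we obtain $\langle\beta|\emptyset|\alpha\rangle_\gamma\doteq\langle\beta^0|L|\alpha^0\rangle_{\gamma^0}$, where $L\subset S^3$ is a surgery link for $M$. Isotopies and slides over $\alpha^0$ and $\beta^0$ move $L$ into a small disc of $\Sigma$ away from the curves. By Lemma 4.2, the value is the unnormalized Hennings evaluation of $L$ times $\langle\beta^0|\emptyset|\alpha^0\rangle_{\gamma^0}$.

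Each torus contributes to the last factor an integral evaluated on some $\Lambda_t$, up to multiplication by powers of $a$. This is $\doteq1$ by (I). The values of the $\pm1$-framed unknots are $\doteq1$ by Lemma 4.3. ∎

### 4.3. Proof of Proposition 4.1

By Lemma 4.4, it remains to prove the following.

**Lemma 4.5.** *A framed integral normal o-graph $\Gamma$ determines an admissible diagram of $M$ with $\langle\beta|\emptyset|\alpha\rangle_\gamma\doteq Z(\Gamma;H)$. The intersection matrix of this diagram is $B-1$ up to a permutation.*

*Proof.* **The diagram.** A *pass* is one of the two strands at a vertex of $\Gamma$. For each pass $\pi$, take oriented circles $\alpha_\pi$ and $\beta_\pi$. We let them meet at the following crossings:

- a positive crossing $p_\pi$ of $\beta_\pi$ with $\alpha_\pi$;
- for each edge $\mathsf f$ from $\pi$ to $\pi'$, a negative crossing $n_{\mathsf f}$ of $\beta_\pi$ with $\alpha_{\pi'}$;
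- for each vertex with over pass $\pi$ and under pass $\pi'$, a crossing of $\beta_\pi$ with $\alpha_{\pi'}$ which has the sign of the vertex.

The circle $\alpha_\pi$ consists of an arc $\alpha^+$ from the incoming $n_{\mathsf f}$ to $p_\pi$, and a return arc $\alpha^-$. The circle $\beta_\pi$ consists of an arc $\beta^+$ from $p_\pi$ to the outgoing $n_{\mathsf f}$, and a return arc $\beta^-$. The vertex crossings lie on the arcs $\alpha^+$ and $\beta^+$, and the base points lie on the return arcs.

The signs determine an oriented surface $\Sigma_0$, a plumbing of annuli around these circles. The assertion on the intersection matrix is immediate.

Define $\gamma$ on $\Sigma_0$ by putting $g$ on each return arc just after its base point. In addition, put $g^{-w(\mathsf f)}$ on $\beta$ just before $n_{\mathsf f}$, and $g^{w(\mathsf f)}$ just after it. Every curve then has holonomy $g$.

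Let us evaluate this diagram. By (4.1), the crossing $n_{\mathsf f}$, with its adjacent integral and cointegral, acts as $S^{2w(\mathsf f)}$ up to $\doteq$. The crossing $p_\pi$ passes the last coproduct factor on $\alpha_\pi$ to the first product factor on $\beta_\pi$. The vertex crossing acts as $W^{\pm1}$. So the value is $\doteq Z(\Gamma;H)$.

**The boundary.** Draw every crossing with both strands pointing upward, and call its top and bottom corners *cusps*. Along an edge $\mathsf f$, the boundary of $\Sigma_0$ consists of four lines.

| line | sides which it follows | cusps |
|---|---|---|
| $s_\infty$ | left of $\alpha^-$, left of $\beta^-$ | 0 |
| $s_{01}$ | left of $\alpha^+$, right of $\beta^-$ | 2 |
| $s_{12}$ | right of $\alpha^-$, left of $\beta^+$ | 2 |
| $s_{02}$ | right of $\alpha^+$, right of $\beta^+$ | 0 |

The lines $s_\infty$ form a single circle, since $\Gamma$ has one component. This circle touches all base points, alternately and on the left of the curves.

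We match the other three lines with the edges $01$, $12$, $02$ of the triangle $\mathsf f$. At a vertex crossing of either sign they are joined as follows.

| connection | edge of the tetrahedron |
|---|---|
| $s_{01}$ continues along the over pass | $01$ |
| $s_{12}$ continues along the under pass | $23$ |
| over $s_{12}$ to under $s_{01}$, left corner | $12$ |
| over $s_{02}$ to under $s_{02}$, right corner | $03$ |
| over $s_{02}$ to under $s_{01}$, cusp | $02$ |
| over $s_{12}$ to under $s_{02}$, cusp | $13$ |

This is how the faces of the tetrahedron meet along its edges. So the remaining boundary circles correspond to the edges $\mathsf e$ of the triangulation. Let $\Sigma$ be obtained by filling them with discs.

**The rotation structure.** Orient each filled circle as the boundary of its disc. Each cusp contributes a counterclockwise half turn.

The lines $s_{01}$ and $s_{12}$ run forward along $\Gamma$. On each of them the two cusps cancel the return arc, which is traversed backward. What remains is $g^{-w(\mathsf f)}$. The line $s_{02}$ runs backward and contributes $g^{w(\mathsf f)}$. So the holonomy around the circle of $\mathsf e$ is $g$ raised to the power
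$$-\sum_{\mathsf f}[\partial\mathsf f:\mathsf e]\,w(\mathsf f)+\frac{n(\mathsf e)}2 .$$
By (3.1) this exponent is $1$. Hence $\gamma$ extends over $\Sigma$.

**The manifold.** Attach 2-handles to $\Sigma_0\times[-1,1]$ along $\alpha$ below and along $\beta$ above. Each thickened annulus together with its 2-handle is a ball, and these balls are glued along the squares at the crossings. The four balls at a vertex of $\Gamma$ are glued in a chain. So they form one ball with four squares $n_{\mathsf f}$.

On its boundary, the six arcs in the second table join the four squares as a complete graph. This graph has a unique embedding in the sphere, up to homeomorphism. The gluing of two squares is determined by the three labelled lines $s_{ij}$. So we have obtained a regular neighborhood of the dual graph of the triangulation, together with the attaching circles of the dual 2-cells.

Filling these circles gives $M$ minus a ball. The circle $s_\infty$ divides its boundary sphere into two discs, which are $\Sigma$ compressed along $\alpha$ and along $\beta$. Thus $(\Sigma,\alpha,\beta)$ is a Heegaard diagram of $M$ minus a ball. ∎

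**Remark 4.6.** Throughout the paper, $M$ carries the orientation of $\Sigma\times[-1,1]$. This fixes the convention for which tetrahedra are positive. With the opposite convention, $J^{\mathfrak g}_M(q)$ is replaced by $J^{\mathfrak g}_M(q^{-1})$ in Theorem 1.2.

## 5. Invariant for quantum Borel subalgebras

### 5.1. Proof of Theorem 1.2

The first assertion is Proposition 2.3. For the second we use two known results on integral homology spheres.

- [HL] The element $J_M^{\mathfrak g}\in\widehat{\mathbb Z[q]}$ satisfies $J_M^{\mathfrak g}(1)=1$. Its value at a root of unity is the WRT invariant whenever the latter is defined.
- [CDGS] The Hennings invariant of the small quantum group of $\mathfrak g$ equals the WRT invariant at every root of unity where both are defined. For $\mathfrak{sl}_2$ this is due to [CKS].

We need these only at roots $\zeta$ of large prime order $\ell$.

For such $\zeta$, take $\bar H_\zeta$ as in Proposition 2.3. Its group-like elements and its characters form groups of order $\ell^r$. We have $S^2E_i=\zeta^{-d_i}E_i$, so $S^2$ acts in degree $\beta$ by $\zeta^{-(\rho,\beta)}$, where $\rho$ is the Weyl vector. Hence Section 4 applies.

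A cointegral has degree $(\ell-1)2\rho$, and $S^2$ acts on it by $\kappa^{\pm1}$. Therefore $\kappa=\zeta^{\pm2(\rho,\rho)}$, with a sign independent of $\zeta$. By Proposition 4.1 there is $k\in\mathbb Z[\frac12]$, independent of $\zeta$, such that
$$Z(\Gamma;\bar H_\zeta)=\zeta^k\,Z_{\mathrm{Hen}}(M;D(\bar H_\zeta)).$$

Twisting $\bar H_\zeta$ by the bicharacter $\zeta^{-\langle\,,\rangle/2}$ of $Q/\ell Q$ changes the braiding to $\zeta^{(\,,)/2}$. The result is the Borel subalgebra of the small quantum group. A cocycle twist does not change the braided category of modules over the double. For the Borel subalgebra, this category is the product of the module category of the small quantum group and a pointed modular category on $Q/\ell Q$; see [CK] for this comparison in the case of $\mathfrak{sl}_2$. The ribbon structures agree, since the groups of invertible objects have odd order.

The Hennings invariant depends only on the ribbon category [Ly], and it is multiplicative under products. For a pointed modular category it equals $1$ on integral homology spheres. So $Z_{\mathrm{Hen}}(M;D(\bar H_\zeta))=J_M^{\mathfrak g}(\zeta)$.

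Put $Z=\varepsilon^NZ(\Gamma;U_q(\mathfrak g^+))$. By Theorem 1.1(2),
$$Z(\zeta)=\zeta^kJ_M^{\mathfrak g}(\zeta)$$
for all $\zeta$ of large prime order.

It remains to see that $k$ is an integer. Expand $Z=a_0+a_1(q-1)+\cdots$ and $J_M^{\mathfrak g}=1+b_1(q-1)+\cdots$, with integer coefficients. Reducing the last identity modulo $\zeta-1$ gives $a_0\equiv1\pmod\ell$ for all large primes $\ell$, so $a_0=1$. Reducing it modulo $(\zeta-1)^2$ then gives $a_1\equiv k+b_1\pmod\ell$, so $k=a_1-b_1$.

Now $Z$ and $q^kJ_M^{\mathfrak g}$ both lie in $\widehat{\mathbb Z[q]}$, and they agree at infinitely many roots of prime order. By [Ha1] they are equal. ∎

Combining this with Theorem 1.1(2), we return to finite dimensional algebras, now with no condition on the root of unity.

**Corollary 5.1.** *For every simple $\mathfrak g$ and every root of unity $\zeta$, we have*
$$J_M^{\mathfrak g}(\zeta)=\zeta^{-k}Z(M,f;\bar H_\zeta),$$
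*where $k$ is the integer of Theorem 1.2.*

### 5.2. The case of $\mathfrak{sl}_2$ and the quantum dilogarithm

For $U_q(\mathfrak{sl}_2^+)$, the $q$-binomial theorem gives
$$W(E^iK^c\otimes E^jK^e)=\sum_{k+l=j}\binom jk_q\,q^{ck}\,E^{i+k}K^{c+e+l}\otimes E^lK^e,$$
$$W^{-1}(E^iK^c\otimes E^jK^e)=\sum_{k+l=j}(-1)^k\binom jk_q\,q^{(c-e-l)k-k(k+1)/2}\,E^{i+k}K^{c-e-j}\otimes E^lK^e.$$
We also have $S^{2w}(E^iK^c)=q^{-wi}E^iK^c$.

Put $[j]_q=(1-q^j)/(1-q)$, and define
$$\partial_q(E^jK^e)=[j]_qE^{j-1}K^e,\qquad W_0(x\otimes E^lK^e)=xK^{l+e}\otimes E^lK^e .$$
Then
$$W=W_0\circ\exp_q(R_E\otimes\partial_q),\qquad \exp_q(z)=\sum_{k\ge0}\frac{z^k}{[k]_q!}=\frac1{((1-q)z;q)_\infty}.$$
So the tetrahedron operator is the quantum dilogarithm, up to the monomial factor $W_0$.

Since $1-B$ is invertible over $\mathbb Z$, the exponents of $K$ in a diagonal entry are integer linear functions of the exponents of $E$. Hence $Z_t$ is a sum over lattice points in a cone. Each term is a sign, times $q$ raised to a quadratic polynomial, times a power of $t$, times one $q$-binomial coefficient for each tetrahedron. By Theorem 1.2, the Abel sum of this series is $\varepsilon q^kJ_M^{\mathfrak{sl}_2}$.

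**Example 5.2.** Take one positive tetrahedron. Glue $123$ to $012$ with weight $-2$, and $013$ to $023$ with weight $1$. This satisfies (3.1) and represents a framed $S^3$. The formulas above give the series displayed in the introduction.

Here $\det(1-tB)=1-t-t^2$, so $\varepsilon=-1$. For $q=e^h$, we can sum the first two coefficients using $\sum\binom{k+l}{k}x^ky^l=(1-x-y)^{-1}$. At $t=1$ we get $-1+h+O(h^2)$. By Theorem 1.2 the whole Abel sum is $-q^k$, so it equals $-q^{-1}$. By Theorem 1.1(2), the finite dimensional invariant at $\zeta$ is $\zeta^{-1}$. This agrees with the calculation for $S^3$ in [MST, Section 5].

## References

[BP] R. Benedetti, C. Petronio, *Branched standard spines of 3-manifolds*, Lecture Notes in Math. 1653, Springer, 1997.

[BV] D. Bar-Natan, R. van der Veen, *Perturbed Gaussian generating functions for universal knot invariants*, arXiv:2109.02057.

[CC] L. Chang, S. X. Cui, *On two invariants of three manifolds from Hopf algebras*, Adv. Math. 351 (2019).

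[CDGS] W. Cheong, A. Doser, M. Gray, S. F. Sawin, *Relationship of the Hennings and Chern–Simons invariants for higher rank quantum groups*, arXiv:1701.01423.

[CK] Q. Chen, T. Kerler, *Integrality and gauge dependence of Hennings TQFTs*, arXiv:1305.7498.

[CKS] Q. Chen, S. Kuppum, P. Srinivasan, *On the relation between the WRT invariant and the Hennings invariant*, arXiv:0709.2318.

[DKP] C. De Concini, V. G. Kac, C. Procesi, *Quantum coadjoint action*, J. Amer. Math. Soc. 5 (1992).

[FK] L. D. Faddeev, R. M. Kashaev, *Quantum dilogarithm*, Modern Phys. Lett. A 9 (1994).

[GSWZ] S. Garoufalidis, P. Scholze, C. Wheeler, D. Zagier, *The Habiro ring of a number field*, arXiv:2412.04241.

[Ha1] K. Habiro, *Cyclotomic completions of polynomial rings*, Publ. RIMS 40 (2004).

[Ha2] K. Habiro, *A unified Witten–Reshetikhin–Turaev invariant for integral homology spheres*, Invent. Math. 171 (2008).

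[He] M. Hennings, *Invariants of links and 3-manifolds obtained from Hopf algebras*, J. London Math. Soc. 54 (1996).

[HL] K. Habiro, T. T. Q. Lê, *Unified quantum invariants for integral homology spheres associated with simple Lie algebras*, Geom. Topol. 20 (2016).

[HuL] V. Huynh, T. T. Q. Lê, *On the colored Jones polynomial and the Kashaev invariant*, J. Math. Sci. 146 (2007).

[Kac] V. G. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge Univ. Press, 1990.

[KR] L. H. Kauffman, D. E. Radford, *Invariants of 3-manifolds derived from finite dimensional Hopf algebras*, J. Knot Theory Ramifications 4 (1995).

[Ku] G. Kuperberg, *Noninvolutory Hopf algebras and 3-manifold invariants*, Duke Math. J. 84 (1996).

[Lu] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.

[Ly] V. Lyubashenko, *Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity*, Comm. Math. Phys. 172 (1995).

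[MM] J. W. Milnor, J. C. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).

[MST] S. M. Mihalache, S. Suzuki, Y. Terashima, *Quantum invariants of closed framed 3-manifolds based on ideal triangulations*, arXiv:2209.07378.

[Ra] D. E. Radford, *Hopf algebras*, World Scientific, 2012.

[Ri] C. M. Ringel, *Hall algebras and quantum groups*, Invent. Math. 101 (1990).

[Ro] L. Rozansky, *The universal R-matrix, Burau representation, and the Melvin–Morton expansion of the colored Jones polynomial*, Adv. Math. 134 (1998).

[RT] N. Reshetikhin, V. G. Turaev, *Invariants of 3-manifolds via link polynomials and quantum groups*, Invent. Math. 103 (1991).

[W] E. Witten, *Quantum field theory and the Jones polynomial*, Comm. Math. Phys. 121 (1989).
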